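# The Schwarzian theory is free: global Darboux coordinates on all elliptic and exceptional Virasoro orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alekseev, Chekeres and Youmans conjectured that the elliptic and exceptional Virasoro coadjoint orbits, in particular Diff(S¹)/PSL(2,ℝ), admit global rotation-equivariant Darboux charts. We prove the conjecture for all these orbits, using explicit coordinates built from the spectrum of the Hill operator. We also prove the statement about path integrals that motivated it. For the orbits among these that carry a finite Schwarzian measure, the coordinates extend to the rough diffeomorphisms on which the measure lives. There they are independent Gaussian variables, and they almost surely determine the field.

## 1. Introduction

### Setting

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\kappa>0$. For a smooth orientation-preserving diffeomorphism $f$ of $\mathbb T$, put
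$$q_f=-\kappa^2f'^2-\tfrac12\operatorname{Sch}(f),\qquad \operatorname{Sch}(f)=f'''/f'-\tfrac32(f''/f')^2 .$$
These potentials form a Virasoro coadjoint orbit $\mathcal O_\kappa=\mathrm{Stab}_\kappa\backslash\mathrm{Diff}(\mathbb T)$. If $\kappa\notin\pi\mathbb N$, the orbit is *elliptic* and the stabilizer is the rotation group. If $\kappa=\pi r$, the orbit is *exceptional* and the stabilizer is the $r$-fold cover of $\mathrm{PSL}(2,\mathbb R)$. The *Teichmüller orbit* $\mathcal O_\pi$ is the field space of the Schwarzian theory of JT gravity and the SYK model.

Tangent vectors have the form $\mathcal D_q\eta$, where $\mathcal D_q=-\frac12\partial^3+2q\partial+q'$. The Kirillov–Kostant–Souriau form and the moment map of rotations are
$$\omega(\mathcal D_q\eta,\dot q)=\int_{\mathbb T}\eta\,\dot q,\qquad H(q)=\int_{\mathbb T}q .$$
The function $H$ is the Schwarzian action. Up to constant factors these are the objects of [ACY], with $b_0=c\kappa^2/24\pi^2$.

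The path integral with weight $e^{-\beta H}$, $\beta>0$, was constructed rigorously by Bauerschmidt, Losev and Wildemann [BLW], following Belokurov and Shavgulidze. Let $B$ be the Banach space of mean-zero functions on $\mathbb T$ with
$$\|u\|_B^{20}=\iint\frac{|u(x)-u(x')|^{20}}{|x-x'|^{10}}\,dx\,dx'<\infty .$$
It embeds in $C^{2/5}$, and smooth functions are dense in it. It carries the law $\mathbb W$ of the Brownian bridge with variance parameter $2/\beta$, recentred to have mean zero. Let $\mathcal X\cong\mathbb T\times B$ be the space of diffeomorphisms with $f'=e^u/\int e^u$, $u\in B$, parametrized by $(f(0),u)$. Set
$$d\mathcal M_\kappa=\exp\Big(\beta\kappa^2\!\int f'^2\Big)\,df(0)\,d\mathbb W(u).$$
We use three facts from [BLW, Theorems 1, 3, 4].

* **(M1)** $\mathcal M_\kappa$ is finite for $\kappa<\pi$.
* **(M2)** For every smooth diffeomorphism $\psi$,
$$\int F\,d\mathcal M_\kappa=\int F(\psi\circ f)\exp\Big(-\beta\!\int\big(q_\psi\circ f+\kappa^2\big)f'^2\Big)d\mathcal M_\kappa .$$
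* **(M3)** $\mathcal M_\pi$ is $\mathrm{PSL}(2,\mathbb R)$-invariant, and its quotient $\overline{\mathcal M}$ by Haar measure is finite.

For $0<\kappa\le\pi$, normalization gives the *Schwarzian probability measure* $\mathbb P_\kappa$ on $\widehat{\mathcal O}_\kappa=\mathrm{Stab}_\kappa\backslash\mathcal X$. For $\kappa>\pi$ the action is unbounded below.

### Previous results

Stanford and Witten [SW] argued by formal localization that the theory is one-loop exact. Alekseev, Chekeres and Youmans [ACY] proposed that it is in fact free. They constructed global equivariant Darboux charts for $b_0\le0$. They conjectured that such charts exist for $0<b_0\le c/24$ and, in their Section 4, for all $b_0>0$.

Alekseev and Meinrenken [AM] obtained global Darboux coordinates on Teichmüller spaces of surfaces with ideal boundary. Their construction uses Fenchel–Nielsen parameters and does not apply to the disc. The global linearization theorem of Karshon and Ziltener [KZ] requires finite dimension and a proper moment map.

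On finite-gap submanifolds, the action variables used below are known [VN, DKPS], as is the formula for $H$ in terms of them. The partition function and non-crossing correlators of the Schwarzian measure were computed rigorously in [BLW, L]. For a different random operator, the Zakharov–Shabat operator with white-noise potential, laws of some spectral data are computed in [N].

To my knowledge, no case of the conjecture was known.

### Results

Let $\mathbb N_\kappa=\{n\ge1:\pi n\ne\kappa\}$ and $\sigma_n=\operatorname{sign}(\pi n-\kappa)$. Let $\mathfrak s_\kappa$ be the Fréchet space of rapidly decreasing complex sequences indexed by $\mathbb N_\kappa$. The coordinates $w=(w_n)_{n\in\mathbb N_\kappa}$ are defined in (2.4). They do not depend on $\beta$.

**Theorem A.** *For every $\kappa>0$, the map $w:\mathcal O_\kappa\to\mathfrak s_\kappa$ is a diffeomorphism onto $\mathfrak s_\kappa$, and*
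$$\omega=i\sum_n\sigma_n\,d\bar w_n\wedge dw_n,\qquad H=-\kappa^2+2\pi\sum_n\sigma_nn|w_n|^2,\qquad w_n(q(\cdot+t))=e^{2\pi int}w_n(q).$$

**Theorem B.** *Let $0<\kappa\le\pi$ and $\beta>0$. The functions $w_n$ extend continuously to $\widehat{\mathcal O}_\kappa$. Their joint law under $\mathbb P_\kappa$ is*
$$\nu_\kappa=\bigotimes_{n\in\mathbb N_\kappa}2n\beta\,e^{-2\pi n\beta|w_n|^2}\,d^2w_n .$$
*The map $w$ is injective on a Borel set of full measure. Hence it is an isomorphism of probability spaces from $(\widehat{\mathcal O}_\kappa,\mathbb P_\kappa)$ to $(\mathbb C^{\mathbb N_\kappa},\nu_\kappa)$.*

Theorem A proves the conjecture in its stronger form, including the orbits on which the action is indefinite. For $\kappa\le\pi$, the field
$$U(x)=\sum_{n\in\mathbb N_\kappa}(\pi n)^{-1/2}\big(w_ne^{2\pi inx}+\bar w_ne^{-2\pi inx}\big)$$
has action $H=-\kappa^2+\frac14\int U'^2$. Theorem B says that $U$ is exactly a free field, and that every observable of the Schwarzian theory is a function of it. In particular, rotating the $w_n$ separately gives an infinite-dimensional torus of symmetries of the Schwarzian measure.

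Theorem A is proved by rescaling the radii of the Birkhoff coordinates of KdV. Those coordinates are known for potentials in $H^{-1}$, and a typical $f$ is too rough for $q_f$ to be such a potential. Theorem B therefore needs separate arguments, which occupy Sections 4–6.

## 2. The coordinates

### Spectral data

Let $f\in\mathcal X$, $y=f(x)$ and $\rho=(f^{-1})'$. For smooth $f$, the substitution $\psi=f'^{-1/2}\varphi\circ f$ turns $-\psi''+q_f\psi=\lambda\psi$ into
$$-\varphi''-\kappa^2\varphi=\lambda\rho(y)^2\varphi. \tag{2.1}$$
This equation makes sense for all $f\in\mathcal X$. The transfer matrix for $(\varphi,\varphi')\circ f$ solves
$$\partial_xM=\begin{pmatrix}0&f'\\-\kappa^2f'-\lambda/f'&0\end{pmatrix}M,\qquad M(0,\lambda)=1. \tag{2.2}$$
As an element of $C^1[0,1]$, it depends analytically on $(u,\lambda,\kappa)$.

We use standard Floquet theory [E]. The monodromy $M(\lambda)=M(1,\lambda)$ is entire of order at most $1/2$. With $\Delta=\operatorname{tr}M(\lambda)$, the zeros of $\Delta^2-4$ are $\lambda_0<\lambda_1^-\le\lambda_1^+<\lambda_2^-\le\cdots$. Put
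$$G_n=[\lambda_n^-,\lambda_n^+],\qquad \gamma_n=\lambda_n^+-\lambda_n^-,\qquad E=[\lambda_0,\infty)\setminus\bigcup_n(\lambda_n^-,\lambda_n^+),\qquad\Omega=\mathbb C\setminus E .$$
Define the entire function $\chi_n$ by $\Delta^2-4=(\lambda_n^+-\lambda)(\lambda-\lambda_n^-)\chi_n$.

The quasimomentum $k$, with $\Delta=2\cos k$, is holomorphic in the upper half-plane and continuous up to $\mathbb R$. Its imaginary part $v$ is the logarithm of the spectral radius of $M(\lambda)$. Thus $v$ is continuous on $\mathbb C$, positive and harmonic in $\Omega$, and zero on $E$. On $\mathbb R$, the function $\operatorname{Re}k/\pi$ is the mean density of zeros of real solutions. It is nondecreasing, vanishes up to $\lambda_0$, and equals $n$ exactly on $G_n$.

The zeros of $M_{12}(\lambda)$ are simple, with one zero $\mu_n$ in each $G_n$. Put $\epsilon_n=1$ if $|M_{22}(\mu_n)|\ge1$, and $\epsilon_n=-1$ otherwise. For smooth $f$, all these data agree with those of $-\partial^2+q_f$. We use the same notation for any periodic potential.

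By the min–max principle (with $\lambda_0^\pm=\lambda_0$),
$$\lambda_n^\pm\ \text{ lies between }\ \frac{\pi^2n^2-\kappa^2}{\max\rho^2}\ \text{ and }\ \frac{\pi^2n^2-\kappa^2}{\min\rho^2}. \tag{2.3}$$
So $0$ is interior to $E$, and the points of $G_n$ have sign $\sigma_n$. The function $k$ continues analytically to a neighbourhood of $0$, and $k(0)=\kappa$.

When $\gamma_n>0$, let $h_n$ be the bounded continuous function on $\mathbb C$ that is harmonic in $\Omega$, equals $1$ on $E\cap(-\infty,\lambda_n^-]$, and vanishes on the rest of $E$. For $n\in\mathbb N_\kappa$ define
$$\boxed{\,J_n=\frac1\pi\int_{G_n}v(\lambda)\frac{d\lambda}{\lambda},\qquad\theta_n=\pi\sum_{m\ge1}\epsilon_m\,h_n(\mu_m),\qquad w_n=\sqrt{|J_n|}\,e^{i\theta_n}.\,} \tag{2.4}$$
Set $w_n=0$ if $\gamma_n=0$. The angles are the Abel map, in the harmonic-measure form of Sodin and Yuditskii [SY].

### Convergence and continuity

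Write $\lambda=\lambda_0+\zeta^2$ and regard functions of $\lambda$ as even functions of $\zeta$. Let $\tilde E\subset\mathbb R$ be the preimage of $E$. By (2.3), $|\zeta|\asymp n$ on $G_n$. In Lemmas 1 and 2, constants are locally uniform in $(f,\kappa)$.

**Lemma 1.** *We have $|\operatorname{Im}\zeta|\le v\le|\operatorname{Im}\zeta|+C(1+|\zeta|)^{3/5}$. In the upper half $\zeta$-plane, $v-\operatorname{Im}\zeta$ is the Poisson integral of $v|_{\mathbb R}$.*

*Proof.* Let $|\lambda|\ge1$. As in [CDS], mollify $\log f'$ at scale $|\lambda|^{-1/2}$ to get $\tilde u$. Then $|\tilde u-\log f'|\le C|\lambda|^{-1/5}$ and $|\tilde u'|\le C|\lambda|^{3/10}$. The periodic gauge transformation $\operatorname{diag}(e^{-\tilde u/2},\lambda^{-1/2}e^{\tilde u/2})$ turns the matrix in (2.2) into
$$\sqrt\lambda\begin{pmatrix}0&1\\-1&0\end{pmatrix}+O(|\lambda|^{3/10}).$$
It follows that $v=|\operatorname{Im}\sqrt\lambda|+O(|\lambda|^{3/10})$. The upper bound is Gronwall's inequality. For the lower bound we may assume $|\operatorname{Im}\sqrt\lambda|\gg|\lambda|^{3/10}$. Then the cone in which the expanding component dominates is invariant, and that component grows at the stated rate.

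The Herglotz representation of the positive harmonic function $v$ gives the remaining claims. ∎

Let $g$ be the Green function of $\Omega$, with $g(\cdot,\mu)=0$ for $\mu\in E$.

**Lemma 2.** *For all sufficiently large $t$ and real $\xi$, the following hold.*

*(a) Suppose $h$ is continuous on $\{|\zeta|\ge t\}$, harmonic off $\tilde E$, zero on $\tilde E$, and $0\le h\le1$. Then $h(\xi)\le Cv(\xi)\,t^{9/10}|\xi|^{-19/10}$ for $|\xi|\ge2t$.*

*(b) $g(\lambda_0+\xi^2,\lambda_0-t^2)\le Cv(\xi)\,t^{9/10}(t+|\xi|)^{-19/10}$.*

*Proof.* We start with a local bound in the spirit of Benedicks [B]. The function $r^{-2}\big(\operatorname{Re}(\zeta-\xi)^2+2rv(\zeta)\big)$ is harmonic off $\tilde E$ and nonnegative on $\tilde E$. By Lemma 1 it is at least $1$ on the circle $|\zeta-\xi|=r$. So any continuous $h\ge0$ on this disc, harmonic off $\tilde E$ and zero on $\tilde E$, satisfies
$$h(\xi)\le\frac{2v(\xi)}r\sup_{|\zeta-\xi|\le r}h. \tag{2.5}$$

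(a) Put $m(r)=\sup_{|\zeta|\ge r}h$ for $r\ge t$. By (2.5), $h(\xi)\le4v(\xi)m(|\xi|/2)/|\xi|$. For $|\xi|\ge2r$ this is at most $Ct^{-2/5}m(r)$. The maximum principle in $\{|\zeta|>2r\}\setminus\mathbb R$ then gives
$$m(\Lambda r)\le C(t^{-2/5}+\Lambda^{-1})\,m(r)\le\Lambda^{-9/10}m(r),$$
if we choose first $\Lambda$ and then $t$ large. Hence $m(r)\le C(t/r)^{9/10}$. Substituting this into the bound for $h(\xi)$ proves (a).

(b) Let $h(\zeta)=g(\lambda_0+\zeta^2,\lambda_0-t^2)$ and $S=\sup_{\mathbb R}h<\infty$. Comparison with the Green functions of the half-planes gives $h\le\log5+S$ outside the discs $|\zeta\pm it|<t/2$. By (2.5) with $r=(t+|\xi|)/3$,
$$h(\xi)\le6(\log5+S)\,v(\xi)/(t+|\xi|).$$
For large $t$ this forces $S\le1$, which proves (b) for $|\xi|\le4t$. For larger $|\xi|$, apply (a) to $h/3$ on $\{|\zeta|\ge2t\}$. ∎

**Corollary 3.** *The function $w_n$ is well defined and jointly continuous in $f\in\mathcal X$ and $\kappa\ne\pi n$. It is invariant under $\mathrm{Stab}_\kappa$.*

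*Proof.* The action $J_n$ is continuous, which settles continuity where $\gamma_n=0$. Where $\gamma_n>0$, Lemmas 1 and 2 give $h_n(\mu_m)=O(m^{-13/10})$ locally uniformly. So it suffices to treat each term of $\theta_n$.

As $(f,\kappa)$ converges, so do the band edges. The functions $h_n$ are locally equicontinuous, because bands have positive length. Every limit solves the limiting Dirichlet problem, so $h_n$ converges locally uniformly. The point $\mu_m$ varies continuously. The sign $\epsilon_m$ is locally constant unless $\mu_m\in E$. In that case $h_n(\mu_m)\in\{0,1\}$, and the sign is irrelevant modulo $2\pi$.

Invariance holds for smooth $f$, hence for all $f$. ∎

### The actions determine the spectrum

**Proposition 4.** *If $f_1,f_2\in\mathcal X$ have the same $J_n$ for all $n\in\mathbb N_\kappa$, then $k_1=k_2$.*

*Proof.* Put $A_i(\lambda)=\operatorname{Im}\int_0^\lambda(k_i(t)-\kappa)\,dt/t$. This function is harmonic in the upper half-plane and $C^1$ up to $\mathbb R$. For real $\lambda$,
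$$A_i(\lambda)=\int_0^\lambda v_i(t)\frac{dt}t,\qquad\frac{\partial A_i}{\partial\operatorname{Im}\lambda}=\frac{|\operatorname{Re}k_i-\kappa|}{|\lambda|}.$$
Suppose $|\operatorname{Re}k_1-\kappa|<|\operatorname{Re}k_2-\kappa|$ at $\lambda$. Then each gap of $f_1$ that meets the segment from $0$ to $\lambda$ has the index of a gap of $f_2$ contained in that segment. Since the actions agree, $A_1(\lambda)\le A_2(\lambda)$.

So $D=A_1-A_2$ has nonnegative upward derivative at every real point where $D>0$. Extend $D$ by $D(\bar\lambda)=D(\lambda)$. Then $D_+=\max(D,0)$ is subharmonic on $\mathbb C$.

Far out on the negative axis, both $A_i$ equal $\pi\sum_{\pi n<\kappa}|J_n|$, so $D=0$ there. By Lemma 1,
$$D(\lambda)=\int_0^1(v_1-v_2)(t\lambda)\frac{dt}t=O(|\lambda|^{3/10}).$$
Since $3/10<1/2$, the Phragmén–Lindelöf principle in a slit plane gives $D_+=0$. By symmetry $D=0$, and so $k_1=k_2$. ∎

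## 3. Proof of Theorem A

For $p\in L^2(\mathbb T)$ of mean zero, put $I_n=\frac2\pi\int_{G_n}v\,d\lambda$. Let $\ell^2_s$ be the sequence space with norm $\|(n^sz_n)\|_{\ell^2}$. We use the Birkhoff map $p\mapsto z=(z_n)_{n\ge1}$ of Kappeler and Pöschel [KP, Chapter III and appendices]; see also the summary in [KM, §§1–2]. It satisfies $|z_n|^2=I_n$ and the following properties.

* **(K1)** It is a real-analytic diffeomorphism from the mean-zero Sobolev space $H^s_0$ onto $\ell^2_{s+1/2}$, for each integer $s\ge0$.
* **(K2)** The flow of $\partial_x\nabla I_n$ is isospectral. It multiplies $z_n$ by $e^{it}$ and fixes the other coordinates. Also $\frac12\|p\|_2^2=\sum2\pi nI_n$, so translation by $t$ multiplies $z_n$ by $e^{2\pi int}$.
* **(K3)** For finite-gap $p$, the angle $\pm\arg z_n$ is the sum over $m$ of the integrals, from $\lambda_m^-$ to $(\mu_m,\epsilon_m)$, of the holomorphic differential with periods $2\pi\delta_{mn}$ around the open gaps.
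* **(K4)** On a complex neighbourhood of each $p$, the functions $\tau_n=(\lambda_n^++\lambda_n^-)/2$ and $\gamma_n^2$ are analytic, and $\lambda_n^\pm=\pi^2n^2+O(1)$ uniformly.

**Step 1: the orbit is a graph.** A smooth $q$ lies in $\mathcal O_\kappa$ if and only if $k(0)=\kappa$ and, when $\kappa=\pi r$, also $\gamma_r=0$.

Necessity was shown in Section 2. Conversely, these conditions give a Floquet solution $\psi$ at $\lambda=0$ with unimodular multiplier and $\operatorname{Im}(\bar\psi\psi')=\kappa$. It can be chosen locally smoothly in $q$. Write $\psi=f'^{-1/2}e^{i\kappa f}$, where $f'=|\psi|^{-2}$ is periodic. Counting zeros of $\operatorname{Re}\psi$ gives $\int f'=1$, and then $q=q_f$.

If $\kappa\notin\pi\mathbb N$, let $\ell(p)$ be the point where the quasimomentum of $p$ equals $\kappa$. It is analytic in $p$, because $\Delta'\ne0$ where $|\Delta|<2$. If $\kappa=\pi r$, let $\ell=\tau_r$ and restrict to $z_r=0$. By (K1), the map $q=p-\ell(p)\mapsto z(p)$ is a diffeomorphism $\mathcal O_\kappa\to\mathfrak s_\kappa$.

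For finite-gap potentials, $2\pi\,\partial_\lambda h_n\,d\lambda$ extends by reflection to a holomorphic differential with periods $\pm2\pi\delta_{mn}$. Hence (K3) gives $\arg z_n=\pm\theta_n+n\pi$. The sign is $+$: under translation $\mu_n$ moves left when $\epsilon_n=1$, so $\theta_n$ winds positively. Replace $z_n$ by $(-1)^nz_n$. By density and Corollary 3, $z_n=\sqrt{I_n}\,e^{i\theta_n}$ on all of $\mathcal O_\kappa$.

**Step 2: $w$ is smooth.** For $p\in L^2$, let $J_n$ denote the action of $p-\ell(p)$. Then $\sqrt2\,\pi n\,w_n=\alpha_nz_n$, where $\alpha_n^2=2\pi^2n^2|J_n|/I_n$.

Parametrize the $n$-th gap of $p$ by $\lambda=\tau_n+t\gamma_n/2$. Since $\sinh^2v=\Delta^2/4-1$, we have
$$v=\tfrac14\gamma_n\sqrt{1-t^2}\;\Theta_n,\qquad \Theta_n=\sqrt{\chi_n}\;\Lambda\big(\gamma_n^2(1-t^2)\chi_n/16\big),\qquad\Lambda(x)=\frac{\operatorname{arsinh}\sqrt x}{\sqrt x}.$$
Therefore
$$\alpha_n^2=\sigma_n\pi^2n^2\,\frac{\int_{-1}^1\sqrt{1-t^2}\,\Theta_n\,(\lambda-\ell)^{-1}dt}{\int_{-1}^1\sqrt{1-t^2}\,\Theta_n\,dt}.$$
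The right side is even in $\gamma_n$. By (K4), $\alpha_n$ is positive and real-analytic, including where $\gamma_n=0$.

On the circle $|\sqrt\lambda-\pi n|=1$ we have $\Delta=2\cos\sqrt\lambda+O(1/n)$. Hence
$$\chi_n=4(\lambda-\pi^2n^2)^{-2}\sin^2\!\sqrt\lambda\,\big(1+O(1/n)\big)$$
on the circle, and inside it by the maximum principle. So $\pi n\Theta_n=1+O(1/n)$. As $\lambda-\ell=\pi^2n^2+O(1)$, we get $\alpha_n=1+O(n^{-2})$, uniformly on a complex neighbourhood of each $p$.

Put $T(z)=(\alpha_n(z)z_n)_{n\in\mathbb N_\kappa}$. We have shown that $T-\mathrm{id}$ is analytic from $\ell^2_s$ to $\ell^2_{s+2}$ for every $s\ge\frac12$. We have also shown that $T(z)\in\mathfrak s_\kappa$ if and only if $z\in\mathfrak s_\kappa$. In particular $w$ is smooth. It is equivariant by (K2).

**Step 3: the symplectic form.** Continue $k$ by reflection across the two bands adjacent to $G_n$. On a small contour around $G_n$,
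$$I_n=\frac i\pi\oint k\,d\lambda,\qquad J_n=\frac i{2\pi}\oint k\,\frac{d\lambda}\lambda,\qquad\nabla k=-\frac{\nabla\Delta}{2\sin k}. \tag{3.1}$$
The gradient $\nabla\Delta(x)$ is the $(1,2)$ entry of the monodromy of $-\partial^2+q$ based at $x$. It is a quadratic form in solutions, so it satisfies the Lenard relation $\mathcal D_q\nabla\Delta=2\lambda\,\partial_x\nabla\Delta$. Thus $\mathcal D_q\nabla J_n=\partial_x\nabla I_n$. By (K2),
$$\omega(\partial_{\theta_n},\cdot)=dJ_n. \tag{3.2}$$

Consider the finite-dimensional manifold on which $z_n\ne0$ exactly for the $n\in\mathbb N_\kappa$ with $n\le N$. On it, the closed form $\omega-\sum d\theta_n\wedge dJ_n$ is annihilated by every $\partial_{\theta_n}$. It is therefore pulled back from the space of the $I_n$.

The reflection $q(x)\mapsto q(-x)$ fixes the $I_n$ and $J_n$, so it preserves this form. But it reverses $\omega$. It also fixes each $\mu_m$ and flips $\epsilon_m$ when $\mu_m\notin E$, so it reverses each $\theta_n$. The form is thus equal to its negative, and vanishes.

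By density, $\omega=\sum d\theta_n\wedge dJ_n=i\sum\sigma_n\,d\bar w_n\wedge dw_n$ on $\mathcal O_\kappa$. Since $H$ generates translations, $dH=\sum2\pi n\,dJ_n$. At $z=0$ we have $H=-\kappa^2$, which gives the formula for $H$.

**Step 4: local invertibility.** Let $z\in\mathfrak s_\kappa$. On $\ell^2_s$, the operator $d_zT$ is the identity plus a compact operator. A kernel vector satisfies $\alpha_n\dot z_n=-z_n\,d\alpha_n(\dot z)$, so it lies in $\mathfrak s_\kappa$. By Step 3 it is a null vector of $\omega$, hence zero.

So $T$ has a local analytic inverse in every $\ell^2_s$, and this inverse preserves $\mathfrak s_\kappa$. In particular, $w(\mathcal O_\kappa)$ is open.

**Step 5: global invertibility.** By Proposition 4, the $|w_n|$ determine the $I_n$. So $w$ determines $z$, and $w$ is injective.

The Gagliardo–Nirenberg inequality gives
$$\Big|\int p\psi^2\Big|\le\tfrac12\|\psi'\|_2^2+C\big(1+\|p\|_2^{4/3}\big)\|\psi\|_2^2 .$$
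By min–max, $|\lambda-\ell(p)|\le C(n^2+\|p\|_2^{4/3})$ on the $n$-th gap of $p$. Hence
$$I_n\le C\big(n^2+\|p\|_2^{4/3}\big)|J_n|,\qquad \|p\|_2^2\le C\sum n^3|J_n|+C\|p\|_2^{4/3}\sum n|J_n| .$$
Suppose $w(q^j)$ converges in $\mathfrak s_\kappa$. The second inequality bounds $\|p^j\|_2$. The first then bounds $z^j$ in every $\ell^2_s$, so a subsequence converges in $\mathfrak s_\kappa$.

The image of $w$ is therefore closed as well as open, and equals $\mathfrak s_\kappa$. The inverse is smooth by Step 4. ∎

## 4. The Gaussian law for $\kappa<\pi$

We derive a differential equation for the law of the actions by integration by parts. The identity involved is a form of the classical KMS condition; compare [AS].

Let $\mathbb E$ denote expectation for the normalized $\mathcal M_\kappa$. Put
$$R=2+\|u\|_B+\|f'\|_\infty+\|1/f'\|_\infty .$$
Call a quantity *tame* if it is bounded by $CR^C$. The constant may depend on fixed indices, but not on $f$. By (M1), the density of $\mathcal M_\kappa$ lies in $L^p(\mathbb W)$ for some $p>1$. By Fernique's theorem, tame quantities therefore have moments of all orders.

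For $a\in C^2(\mathbb T)$, let $V_a$ be the tangent vector $\dot f=a\circ f$. Its norm is at most $CR\|a\|_{C^2}$. Put
$$\mathcal D=-\tfrac12\partial^3-2\kappa^2\partial,\qquad b=f'\circ f^{-1}=1/\rho .$$
For smooth $f$ and $a$ we have $V_aq_f=f'^2(\mathcal Da)\circ f$, and $V_b$ generates translation.

Let $a$ be smooth, and let $F$ be $C^1$ with $F$ and $V_aF$ tame. Differentiating (M2) along the flow $\psi_t$ of $a$ gives
$$\mathbb E[V_aF]=\beta\,\mathbb E\Big[F\int b\,\mathcal Da\,dy\Big]. \tag{4.1}$$
To justify this, note that $R(\psi_t\circ f)\le CR(f)$, and that the weight in (M2) is at most $\exp(C|t|\int f'^2)$. So (M1), with a slightly larger $\kappa$, supplies an integrable majorant.

### An auxiliary angle

We know only that $\theta_n$ is continuous on $\mathcal X$, so we use a smooth substitute. If $J_n>0$, let $\varphi$ be a real (anti)periodic eigenfunction for the simple eigenvalue $\lambda_n^+$. Its Prüfer angle $\vartheta(x)=\arg(\varphi'+i\varphi)(f(x))$ satisfies $\vartheta(x+1)=\vartheta(x)+\pi n$. Put
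$$\phi_n=2\int_0^1\vartheta(x)\,dx\pmod{2\pi}.$$
Translation by $t$ adds $2\pi nt$ to $\phi_n$.

**Lemma 5.**

*(a) $J_n$ is real-analytic on $B$. There is $a_n=a_n(f)\in C^2(\mathbb T)$, of tame norm, with $V_aJ_n=\int a_n\mathcal Da$ for smooth $a$. The field $X_n=V_{a_n}$ descends to a smooth vector field on $B$, equal to $\partial_{\theta_n}$ on $\mathcal O_\kappa$.*

*(b) $\phi_n$ is smooth on $\{J_n>0\}$. Its first two derivatives are tame on each set $\{J_n\ge\varepsilon\}$.*

*(c) Let $\phi=J_n$, or let $\phi=\phi_n$ on $\{J_n\ge\varepsilon\}$. Then $V_a\phi=\int_{\mathbb T}(\Gamma_++b^{-2}\Gamma_-)\,a'\,dy$, where $\Gamma_\pm$ have tame supremum and total variation.*

*Proof.* We first show that $M(x,\lambda)$ is tame for $0\le x\le1$ and $0\le\lambda\le\lambda_n^+$. By (2.3), the coefficient $\kappa^2+\lambda\rho^2$ lies between $Q_-=\kappa^2$ and a tame number $Q_+$. For a real solution, $\varphi'^2+Q_-\varphi^2$ is nonincreasing where $\varphi\varphi'\ge0$, and $\varphi'^2+Q_+\varphi^2$ is nonincreasing where $\varphi\varphi'\le0$. By Sturm comparison, $\varphi\varphi'$ changes sign at most $2n+4$ times per period. So $M$ is tame. By Duhamel's formula, so are its derivatives of each fixed order in $(u,\lambda)$.

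Next let $L=\lambda_{n+1}^--\lambda_0$. Both $L$ and $1/\lambda_n^-$ are tame by (2.3). The function $\chi_n$ has real zeros and order less than one, so it is log-concave between consecutive zeros. At the zeros of $\Delta$ in the two bands adjacent to $G_n$, it is at least $4/L^2$. Hence $\chi_n\ge4/L^2$ on $G_n$, and
$$\int_{G_n}\frac{d\lambda}{\sqrt{\Delta^2-4}}\le\frac{\pi L}2,\qquad|\Delta'(\lambda_n^+)|\ge\frac{\gamma_n}{L^2}. \tag{4.2}$$

(a) Analyticity follows from the contour formula in (3.1). Put $M^x=M(x,\lambda)M(\lambda)M(x,\lambda)^{-1}$ and
$$a_n(f(x))=\frac1{4\pi i}\oint\frac{M^x_{12}}{\sin k}\frac{d\lambda}\lambda .$$
For smooth $f$ this equals $f'\nabla J_n$. That gives the formula for $V_aJ_n$, which extends by continuity. It also gives $X_n=\partial_{\theta_n}$, by (3.2).

The $B$-component of $X_n$ is $a_n'\circ f$ minus its mean. The function $a_n'\circ f$ is the same integral with $M^x_{22}-M^x_{11}$ in the numerator, so it depends analytically on $u$. If $\gamma_n>0$, collapse the contour onto $G_n$ and use (4.2). This shows that $\|a_n\|_{C^2}$ is tame. The case $\gamma_n=0$ follows by continuity.

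(b) Since $v$ is tame on $G_n$, the quantity $1/\gamma_n$ is tame on $\{J_n\ge\varepsilon\}$. By (4.2) and implicit differentiation, $\lambda_n^+$ has tame derivatives.

At $\lambda_n^+$, the matrix $P=M(\lambda)-(-1)^n$ is nilpotent of rank one, and $\Delta'=\operatorname{tr}(PM^{-1}\partial_\lambda M)$. So $1/\|P\|$ is tame. Near a given $f$, take the larger column of $P$ as the initial data of $\varphi$. Then $|\varphi'+i\varphi|^{-1}$ is tame, and (b) follows.

(c) Along $V_a$, the variation of $\log f'$ is $a'\circ f$. Thus, at fixed $\lambda$,
$$V_aM(x)=M(x)\int_0^xM^{-1}\begin{pmatrix}0&f'\\-\kappa^2f'+\lambda/f'&0\end{pmatrix}M\;(a'\circ f)\,dx' .$$
Since $f'dx=dy$ and $dx/f'=b^{-2}dy$, each entry has the stated form. By the proofs of (a) and (b), $V_a\phi$ is a superposition of such entries with tame total weight. ∎

For rough $f$, the expression $V_b\phi$ is undefined. The next lemma replaces it, using the commutator argument of Constantin, E and Titi [CET]. Let $K=K_N$ be convolution with the Fejér kernel of order $N$.

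**Lemma 6.** *For $\phi$ as in Lemma 5(c), we have $V_{K^2b}\,\phi=c_\phi+O(N^{-1/5})$ with a tame constant. Here $c_{J_n}=0$ and $c_{\phi_n}=2\pi n$.*

*Proof.* By continuity at fixed $N$, we may assume that $f$ is smooth. The norms $\|b\|_{C^{2/5}}$ and $\|1/b\|_\infty$ are tame. The kernel satisfies $\int|y|^sK_N(y)\,dy\le C_sN^{-s}$ for $0<s<1$. Together with Bernstein's inequality, this gives the following bounds, with tame constants:
$$\|Kb-b\|_\infty=O(N^{-2/5}),\qquad\|(Kb)'\|_\infty=O(N^{3/5}),\qquad\|K(b^{-2})-(Kb)^{-2}\|_\infty=O(N^{-4/5}).$$
For the last bound, Taylor expand $b^{-2}$ about $Kb(y)$; the linear term averages to zero. Also, for bounded $h$,
$$\|K(\Gamma h)-\Gamma Kh\|_{L^1}\le CN^{-4/5}\|h\|_\infty\operatorname{Var}\Gamma .$$
Therefore, up to errors $O(N^{-1/5})$,
$$V_{K^2b}\phi=\int K(\Gamma_++b^{-2}\Gamma_-)(Kb)'\approx\int\big(\Gamma_++(Kb)^{-2}\Gamma_-\big)(Kb)'\approx-\int b\,d\Gamma_++\int b^{-1}d\Gamma_- .$$
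The last step integrates by parts and then replaces $Kb$ by $b$. For smooth $f$, the final expression is $V_b\phi=c_\phi$. ∎

### Integration by parts

**Lemma 7.**

*(i) Let $F\in C_c^\infty((0,\infty)^d)$ be evaluated at $(J_1,\dots,J_d)$, and let $n\le d$. Then*
$$\sum_{m\le d}\mathbb E[\partial_mF\cdot X_m\phi_n]=2\pi n\beta\,\mathbb E[F].$$

*(ii) Each point of $B$ has a neighbourhood such that $\mathbb E[X_nF]=0$ for every bounded $C^1$ function $F$ with bounded derivative and support in that neighbourhood.*

*Proof.* Take $\phi=\phi_n$ in (i). In (ii), take $\phi=J_n$, and choose a bounded neighbourhood on which two derivatives of $J_n$ are bounded.

Let $c_j=\sqrt2\cos2\pi jy$ and $s_j=\sqrt2\sin2\pi jy$, and let $\Pi_j$ be the orthogonal projection onto their span. Then
$$\mathcal Ds_j=d_jc_j,\qquad\mathcal Dc_j=-d_js_j,\qquad d_j=4\pi j(\pi^2j^2-\kappa^2)\ne0 .$$
The commutator $[V_{s_j},V_{c_j}]$ is a multiple of $V_1$. That field changes only $f(0)$, so it annihilates $\phi$ and $F$.

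Apply (4.1) to $FV_{c_j}\phi$ along $s_j$, and to $FV_{s_j}\phi$ along $c_j$. Subtracting gives
$$\mathbb E\big[V_{s_j}F\,V_{c_j}\phi-V_{c_j}F\,V_{s_j}\phi\big]=\beta d_j\,\mathbb E\big[F\,V_{\Pi_jb}\,\phi\big].$$
By Lemma 5(a), the integrand on the left is $d_j\sum_m\partial_mF\,V_{\Pi_ja_m}\phi_n$ in case (i). In case (ii) it is $-d_jV_{\Pi_ja_n}F$.

Divide by $d_j$ and sum against the finitely many nonzero multipliers of $K^2$. This replaces $\Pi_j$ by $K^2$ on both sides. Now let $N\to\infty$. On the left, $K^2a_m\to a_m$ in $C^2$, with tame bounds. On the right, apply Lemma 6. ∎

**Lemma 8.** *The flow $\Phi^m_t$ of $X_m$ exists for all time from almost every point, and it preserves $\mathbb P_\kappa$. It multiplies $w_m$ by $e^{it}$ and fixes the other $w_n$. On complete trajectories with $J_n>0$,*
$$\frac1{2\pi}\int_0^{2\pi}(X_m\phi_n)\circ\Phi^m_t\,dt=\delta_{mn}. \tag{4.3}$$

*Proof.* For $F$ of small support and small $t$, Lemma 7(ii) applies to $F\circ\Phi^m_t$. It gives $\frac d{dt}\mathbb E[F\circ\Phi_t^m]=0$. Such test functions determine a measure locally, because $\|\cdot\|_B^{20}$ is a polynomial and so provides smooth bump functions. Composing along compact pieces of trajectories shows that $\Phi^m_t$ preserves the measure on its open domain.

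Hence the expected length of a trajectory, up to time $T$ or its explosion time, is at most $T\,\mathbb E\|X_m\|_B<\infty$. A trajectory of finite length converges in $B$ and can be continued. So explosion has probability zero. The same holds backwards in time.

The remaining claims pass to limits of initial points, so it suffices to check them on $\mathcal O_\kappa$. The action on $w$ is given by Lemma 5(a). By Theorem A, the set $\{w_n\ne0\}\subset\mathcal O_\kappa$ is homotopy equivalent to a circle via $\theta_n$. Both $\phi_n$ and $\theta_n$ wind $n$ times under a full translation. So they have the same winding number on every loop, which proves (4.3). ∎

We can now identify the law. Averaging Lemma 7(i) over the flows and using (4.3) gives
$$\mathbb E[\partial_nF]=2\pi n\beta\,\mathbb E[F],\qquad n\le d .$$
On $(0,\infty)^d$, the law of $(J_1,\dots,J_d)$ is therefore a constant multiple of $\prod_ne^{-2\pi n\beta J_n}dJ_n$.

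The boundary of the orthant carries no mass. Indeed, $J_n$ is a nonzero real-analytic function, so its zero set is null for the nondegenerate Gaussian measure $\mathbb W$. By Lemma 8, the law of $(w_1,\dots,w_d)$ is invariant under separate rotations. Hence $w_*\mathbb P_\kappa=\nu_\kappa$ for $0<\kappa<\pi$.

## 5. The Gaussian law on the Teichmüller orbit

We let $\kappa\uparrow\pi$, and use the first action to control the noncompact Möbius directions. Write $\kappa^2=\pi^2-\delta$, and put
$$e(y)=(\cos\pi y,\sin\pi y)^T,\qquad Q(f)=2\int_0^1\rho^2\,ee^T\,dy,\qquad \mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

**The limit of the first action.** Fix $f$ and set $\lambda=\delta l$. Equation (2.1) becomes $-\varphi''-\pi^2\varphi=\delta(l\rho^2-1)\varphi$. By variation of constants, the monodromy is conjugate to
$$-1+\frac\delta{2\pi}\mathsf J(lQ-1)+O(\delta^2).$$
So $v(\delta l)/\delta\to\frac1{2\pi}\sqrt{(-\det(lQ-1))_+}$, locally uniformly in $l$. By (2.3), $G_1/\delta$ stays in a fixed compact subset of $(0,\infty)$. Using
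$$\int_{l_1}^{l_2}\sqrt{(l-l_1)(l_2-l)}\,\frac{dl}l=\pi\Big(\frac{l_1+l_2}2-\sqrt{l_1l_2}\Big),$$
we obtain
$$\lim_{\delta\to0}\frac{2\pi J_1^\kappa(f)}\delta=j(f):=\frac{\operatorname{tr}Q}{2\sqrt{\det Q}}-1. \tag{5.1}$$

**Two integrals over the Möbius group.** For $S\in\mathrm{PSL}(2,\mathbb R)$, the Möbius map $\psi_S$ is defined by $e\circ\psi_S=\pm Se/|Se|$. It satisfies
$$\psi_S'=|Se|^{-2},\qquad Q(\psi_S\circ f)=SQ(f)S^T,\qquad\int\psi_S'^2=\tau(S):=\tfrac12\operatorname{tr}SS^T .$$
In particular, the closed subset of $B$ on which $Q$ is scalar is a cross-section for $\widehat{\mathcal O}_\pi$. So $\widehat{\mathcal O}_\pi$ is a standard Borel space.

The function $\tau$ is the hyperbolic cosine of the distance from the origin in the hyperbolic plane. We may therefore normalize Haar measure so that $\tau$ pushes it to Lebesgue measure on $[1,\infty)$. Choose $S_0$ with $Q(f)$ proportional to $S_0S_0^T$. Then $j(\psi_S\circ f)=\tau(SS_0)-1$, so
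$$\int e^{-j(\psi_S\circ f)}\,dS=1. \tag{5.2}$$

Next, $\int(\psi_S\circ f)'^2dx=\int\psi_S'^2\,b\,dy$. Jensen's inequality for the probability measure $\tau^{-1}\psi_S'^2dy$ gives
$$\exp\Big(-\beta\delta\int\psi_S'^2\,b\Big)\le\int\tau^{-1}\psi_S'(y)^2\,e^{-\beta\delta\tau b(y)}\,dy .$$
Multiplying $S$ on the right by a rotation translates $\psi_S'$. Averaging over rotations therefore replaces $\tau^{-1}\psi_S'^2$ by $1$. Integrating over $\tau$ then gives at most $(\beta\delta)^{-1}\int b^{-1}dy=(\beta\delta)^{-1}$. Since $d\mathcal M_\kappa=e^{-\beta\delta\int f'^2}d\mathcal M_\pi$, the total masses satisfy
$$\beta\delta\,|\mathcal M_\kappa|\le|\overline{\mathcal M}|. \tag{5.3}$$

**Conclusion.** Let $F$ be a continuous function of $w_2,\dots,w_d$ with $0\le F\le1$. By Section 4 and (5.3),
$$\int F(w^\kappa)\,e^{-2\pi J_1^\kappa/\delta}\,e^{-\beta\delta\int f'^2}d\mathcal M_\pi=|\mathcal M_\kappa|\,\frac{\beta\delta}{1+\beta\delta}\,\nu_\pi(F)\le|\overline{\mathcal M}|\,\nu_\pi(F).$$
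By Corollary 3 and (5.1), the integrand converges pointwise to $F(w^\pi)e^{-j}$. Fatou's lemma and (5.2) give $\int F(w^\pi)\,d\mathbb P_\pi\le\nu_\pi(F)$. The same bound for $1-F$ forces equality. Hence $w_*\mathbb P_\pi=\nu_\pi$.

## 6. The coordinates determine the field

Let $0<\kappa\le\pi$, and set $w_1=0$ if $\kappa=\pi$. The variables $n|w_n|^2$, $n\in\mathbb N_\kappa$, are independent exponentials with a common rate. By Chernoff's bound and Borel–Cantelli, almost surely there is $C$ with
$$\sum_{n=n_1}^{n_2}n|w_n|^2\le C\big(n_2-n_1+\log(n_2+1)\big)\qquad\text{for all }1\le n_1\le n_2. \tag{6.1}$$
An injective Borel map between standard Borel spaces has a Borel image and a Borel inverse. So the next proposition completes the proof of Theorem B.

**Proposition 9.** *If $f_1,f_2\in\mathcal X$ have the same coordinates $w$, and these satisfy (6.1), then $f_1\in\mathrm{Stab}_\kappa\circ f_2$.*

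*Proof.* By Proposition 4, the two operators have the same $k$, $E$ and $\Omega$. Normalize $f_i(0)=0$.

**Step 1: the gaps are low.** We show that $v(\xi)=O(\sqrt{\log|\xi|})$ on the real $\zeta$-axis. Put $A(r)=v(\xi+ir)$. The Riesz representation of $v$ gives
$$A(r)-v(\xi)=\frac1{2\pi}\int_{\mathbb R}\log\Big(1+\frac{r^2}{(t-\xi)^2}\Big)\,|d\operatorname{Re}k(t)| ,$$
and each band has mass $\pi$. So $v(\xi)\le A(r)$, and at most $C(1+A(r))$ gaps meet $[\xi-r,\xi+r]$. Their indices are at most $C(|\xi|+r)$, and they form at most two intervals.

The integral of $v\,d\zeta$ over the $n$-th gap is at most $Cn|w_n|^2$. By (6.1), for $r\ge1$,
$$\int_{\xi-r}^{\xi+r}v\le C\big(A(r)+\log(2+|\xi|+r)\big).$$
Split the Poisson integral of Lemma 1 dyadically, and use Harnack's inequality $A(2^jr)\le2^jA(r)$. This gives
$$A(r)\le r+\frac Cr\big(A(r)+\log(2+|\xi|+r)\big).$$
Taking $r=\sqrt{\log|\xi|}$ proves the claim.

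Now put $P=\frac12\sum_{i=1,2}\sum_mg(\cdot,\mu^i_m)$. By Lemma 2(b),
$$P(\lambda_0-t^2)\le C\sum_m\frac{t^{9/10}\sqrt{\log(m+1)}}{(t+m)^{19/10}}=O(\sqrt{\log t}). \tag{6.2}$$
By Harnack's inequality, the tails of the series tend to zero locally uniformly in $\Omega$. By the maximum principle inside loops passing through open gaps, they do so locally uniformly in $\mathbb C$. In particular, $P$ vanishes continuously on $E$.

**Step 2: the Dirichlet data agree.** Let $s_i=M^i_{12}(\lambda)$ and $U_i=\sum_m\epsilon^i_m\,g(\cdot,\mu^i_m)$. We claim that there is a meromorphic function $W$ on $\Omega$ with
$$\log|W|=\tfrac12\big(\log|s_2/s_1|+U_1-U_2\big).$$
The logarithmic singularities of the right side in $\Omega$ have integer coefficients, since $1+\epsilon_m^i$ is even. It remains to consider a loop that crosses $\mathbb R$ once to the left of $\lambda_0$ and once in an open gap $G_n$. Let $\mathbf 1$ be the indicator of its interior. The flux of $g(\cdot,\mu)$ through the loop is $2\pi(h_n(\mu)-\mathbf 1(\mu))$. So the flux of the right side is
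$$\theta_n(f_1)-\theta_n(f_2)-\pi\sum_m\big[(1+\epsilon^1_m)\mathbf 1(\mu^1_m)-(1+\epsilon^2_m)\mathbf 1(\mu^2_m)\big]\in2\pi\mathbb Z .$$
This proves the claim.

Normalize $W>0$ on $(-\infty,\lambda_0)$, so that $W(\bar\lambda)=\overline{W(\lambda)}$. Put $W^*=s_2/(s_1W)$. On the interior of $E$ we have $|W|^2=s_2/s_1>0$. By reflection, $W$ has analytic boundary values there, and $W^*(\lambda\pm i0)=W(\lambda\mp i0)$.

Let $\mathcal G_i=is_i/(2\sin k)$ be the diagonal resolvent kernel of (2.1) at $y=0$. It is a Herglotz function, positive on $(-\infty,\lambda_0)$, and it changes sign across $E$. Comparison with a constant weight gives $\mathcal G_i(\lambda_0-t^2)=O(1/t)$.

The function $\Xi=(W-W^*)\mathcal G_1$ has no jump across $E$, and
$$|\Xi|\le2|\mathcal G_1\mathcal G_2|^{1/2}e^P. \tag{6.3}$$
So $\Xi$ is bounded near each $\mu^i_m\in\Omega$, and grows at most like an inverse square root at band edges. Hence $\Xi$ is entire.

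In the half-planes $\pm\operatorname{Im}\zeta>0$, the function $P$ is nonnegative and harmonic, and $\operatorname{Re}\sqrt{\mathcal G_i}>0$. By (6.3), $\Xi(\lambda_0+\zeta^2)$ is of bounded type in both half-planes. By (6.2), it tends to zero along the imaginary axis.

Krein's theorem [RR, Chapter 6] states that an entire function of bounded type in both half-planes has exponential type, equal to the larger of its two growth rates along the imaginary axis. So our function has type zero. It is bounded on a line, hence constant, and the constant is zero.

Thus $W=W^*$, which gives $U_1=U_2$. Also, $W$ is then meromorphic on $\mathbb C$, with $W^2=s_2/s_1$. Since each $s_i$ has only simple zeros, $\mu^1_m=\mu^2_m$ for all $m$. The identity $U_1=U_2$ now gives $\epsilon^1_m=\epsilon^2_m$ whenever $\mu_m\notin E$.

**Step 3: recovering $f$.** By Hadamard's theorem, $s_2=cs_1$ with $c>0$. The Weyl functions of (2.1) on $[0,\infty)$ are $m_i=(e^{ik}-M^i_{11})/s_i$. The value $M_{11}^i(\mu_m)$ is the Floquet multiplier selected by $\epsilon_m$. Hence
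$$m_1-cm_2=(M^2_{11}-M^1_{11})/s_1$$
is entire and real on $\mathbb R$. So the Herglotz functions $m_1$ and $cm_2$ have the same measure. Comparison with a constant weight gives $m_i(\lambda_0-t^2)=O(t)$, so neither has a linear term. Thus $m_1=cm_2+d$ for some real $d$.

Put $\Psi_f=f'^{-1/2}(\cos\kappa f,\ \kappa^{-1}\sin\kappa f)^T$. Variation of constants turns (2.1) into the canonical system
$$\partial_xY=-\lambda\,\mathsf J\,\Psi_f\Psi_f^T\,Y,$$
which has the same Weyl function. Replacing $\Psi_f$ by $S\Psi_f$, with $S\in\mathrm{SL}(2,\mathbb R)$, replaces $Y$ by $S^{-T}Y$. We can therefore choose $S$ so that $\Psi_{f_1}$ and $S\Psi_{f_2}$ give the same Weyl function.

De Branges' uniqueness theorem [dB] states that limit-point canonical systems on a half-line with the same Weyl function differ by a reparametrization. So
$$\Psi_{f_1}=\pm\sqrt{\eta'}\;S\Psi_{f_2}\circ\eta$$
for an increasing $\eta$ with $\eta(0)=0$. The map $\eta$ is $C^1$, since both coefficient matrices have continuous positive trace.

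Both $\Psi_{f_1}$ and $S\Psi_{f_2}$ have Wronskian $1$. That is, their squared length times their angular speed is $1$. This forces $\eta'^2=1$, so $\eta=\mathrm{id}$.

Therefore $\psi=f_1\circ f_2^{-1}$ satisfies $\Psi_\psi=\pm S\Psi_{\mathrm{id}}$. It follows that $\psi$ is smooth and $q_\psi=-\kappa^2$. That is, $\psi\in\mathrm{Stab}_\kappa$. ∎
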